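\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amsthm}
\usepackage{url}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}

\title{De Praedecessore Sine Alea Quaerendo\\[.6ex]
  \large (\emph{lat.} On Finding the Predecessor Without Dice)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic dictionary on the word RAM that keeps $n$ keys
from a universe of size $u$ in $O(n)$ words, and supports insertions,
deletions and predecessor queries in worst-case time
$O(\lg\lg u)+(\lg\lg n)^{1+o(1)}$. This nearly removes the randomness
from linear-space van Emde Boas trees. More precisely, for every $n$
and $u$ our time is of the order of the optimal \emph{randomized} bound
of P\v{a}tra\c{s}cu and Thorup, plus an additive $(\lg\lg n)^{1+o(1)}$.
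It is therefore always optimal up to a factor $(\lg\lg n)^{o(1)}$, and
optimal up to a constant factor once
$\lg\lg u\ge(\lg\lg n)^{1+\eps}$. The previous deterministic bounds,
from exponential search trees, contain the product of $\lg\lg n$ and a
static search time. For polynomial universes, we reduce the time from
$O((\lg\lg n)^2/\lg\lg\lg n)$ to $(\lg\lg n)^{1+o(1)}$.
\end{abstract}

\section{Introduction}

A dynamic dictionary keeps a set $S$ of $n$ keys from a universe $[u]$,
$u=2^w$, under insertions and deletions.%
\footnote{We write $[k]=\{0,\dots,k-1\}$, $\log x=\log_2x$, and
$\lg x=\log_2(2+x)$.}
Its speed depends on which questions it must answer, and on whether it
may flip coins. We consider three kinds of query:

\begin{description}
\item[Membership:] Decide whether a key $x$ belongs to $S$.
\item[Retrieval:] Report a word of data that was stored with $x$. The
  data can be, for instance, a stable hashcode taken from a free list.
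\item[Predecessor:] Report the largest key of $S$ that is at most $x$,
  together with its data. This query subsumes the other two.
\end{description}

With coins, all three are well understood. Demaine, Meyer auf der
Heide, Pagh and P\v{a}tra\c{s}cu~\cite{demaine} support the first two
in asymptotically optimal space, with constant-time updates that fail
only with polynomially small probability. For the third, the van Emde
Boas tree~\cite{veb} takes $O(\lg w)=O(\lg\lg u)$ time, and hashing
brings its space down from $O(u)$ to $O(n)$
words~\cite{willard83,mehlhorn}.

Without coins, constant-time hashing is now known to be
impossible~\cite{yz}. This seems to be bad news for predecessor search,
because a van Emde Boas query makes $\lg w$ successive hash-table
lookups, and any price for determinism would be paid on each of them.
Indeed, the best deterministic bound in linear space has been a product,
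$O(\lg\lg n\cdot\lg w/\lg\lg w)$~\cite{beame,at}. We show that the price
needs to be paid only once.

\subsection{Our results}

The benchmark is the optimal randomized bound. We state it for keys that
fill a word.

\begin{theorem}[\cite{pt06,pt14}]\label{thm:pt}
For $n\le u/2$, the optimal expected time per operation for dynamic
predecessor search, with randomization allowed, is of the order of
\[
  R(n,w)=1+\min\left\{\frac{\lg n}{\lg w},\
     \frac{\lg w}{\lg(\lg w/\lg\lg n)}\right\}.
\]
\end{theorem}

Our main result, proved in Section~\ref{sec:pred}, reaches this bound
deterministically, up to an additive term. Throughout the paper,
$L=\lg\lg n$, and $F$ denotes a nondecreasing function of the form
\[
  F(b)=2^{O(\sqrt{\lg b\,\lg\lg b})}=b^{o(1)},
\]
where the hidden constant may differ between statements.

\begin{theorem}\label{thm:main}
There is a deterministic dictionary that uses $O(n)$ words and supports
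insertions, deletions and predecessor queries in worst-case time
\[
  O\left(1+\min\left\{\frac{\lg n}{\lg w},\
     \frac{\lg w}{\lg(\lg w/L)}+L\cdot F(L)\right\}\right).
\]
Here $n$ is the current number of keys.
\end{theorem}

Since $n\le2^w$, the second term in the minimum defining $R$ is always
$\Omega(L)$. Our time is thus at most $R\cdot L^{o(1)}$ for all
parameters. When $\lg w\ge L^{1+\eps}$ for a constant $\eps>0$, that term
dominates $L\cdot F(L)$, so our time is $O(R)$ and randomization gives no
asymptotic advantage. Table~\ref{tab} shows some typical cases.

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Word length} & \textbf{Deterministic \cite{at}} &
\textbf{Theorem~\ref{thm:main}} & \textbf{Randomized \cite{pt14}}\\ \hline
$w=\lg^{O(1)}n$ & $O(L^2/\lg L)$ & $L^{1+o(1)}$ & $\Theta(L)$\\
$\lg w=L^c$, $c>1$ & $O(L^{c+1}/\lg L)$ & $O(L^c/\lg L)$ & $\Theta(L^c/\lg L)$\\
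$\lg w=\lg^cn$, $0<c<\frac12$ & $O(\lg^cn)$ & $O(\lg^cn/L)$ & $\Theta(\lg^cn/L)$\\
\hline
\end{tabular}
\caption{Time per operation for dynamic predecessor search in linear
space, with $L=\lg\lg n$. Both deterministic columns are worst-case
bounds.}\label{tab}
\end{table}

The proof needs an unordered dictionary with a trade-off between its
two operations. Let $B\ge w$ be a power of two, and let $B^k\le2^w$. A
\emph{$(B,k)$-dictionary} stores up to $B^k$ keys, each with a pointer
as data, and supports insertions and lookups. It has \emph{exponent}
$c$ if initialization and each insertion take at most $B^c$ time, and
the space after $t$ insertions is at most $(t+1)B^c$ words.
Section~\ref{sec:memb} proves the following.

\begin{theorem}\label{thm:dict}
There is an absolute constant $c_0$ such that, for all $w$, $B$ and $k$
as above, there is a deterministic $(B,k)$-dictionary of exponent $c_0$
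whose lookups take worst-case time $O(b\cdot F(b))$, where $b=\lg k$.
\end{theorem}

Both theorems rest on a method for searching a trie, developed in
Section~\ref{sec:trie}. It is a binary search over the depth in which
most tests are cheap and inconclusive, and a few are repeated at greater
expense. The expensive tests are lookups in dictionaries. A dictionary
is in turn a shallow trie, searched by the same method with dictionaries
of much smaller~$k$.

We fall short of $O(\lg\lg u)$ for polynomial universes by the factor
$F(L)$, which comes from this recursion. We do not know whether some
such factor is necessary. Also, we measure space in words. Our bound
matches the $\Theta(n\lg\frac un)$ bits of~\cite{demaine} only when
$u\ge n^{1+\Omega(1)}$.

\subsection{Previous work}

Static dictionaries have long been available with constant worst-case
query time~\cite{fks}, and can be constructed deterministically in
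nearly linear time~\cite{hmp,ruzic}. Dynamic ones achieve constant time
with high probability~\cite{dm,demaine}. Yingchareonthawornchai and
Zuzic~\cite{yz} recently proved that no deterministic linear-space
dictionary over the universe $[n^2]$ takes constant time. A subsequent
preprint~\cite{nearly} announces nearly tight bounds for deterministic
dictionaries. We claim no priority for what our theorems imply about
membership alone. Our subject is ordered search, for which we know of no
earlier improvement on the following bounds when $w$ is polylogarithmic.

Andersson's exponential search tree~\cite{andersson} turns a static
search structure into a deterministic dynamic one. Each static search
leads to a polynomially smaller subset, so a query makes about $\lg\lg n$
of them. With the static structure of Beame and Fich~\cite{beame} and
the worst-case balancing of Andersson and Thorup~\cite{at}, the time is
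\[
 O\left(\min\left\{\sqrt{\frac{\lg n}{\lg\lg n}},\
   \lg\lg n\cdot\frac{\lg w}{\lg\lg w},\
   \lg\lg n+\frac{\lg n}{\lg w}\right\}\right).
\]
Dynamic fusion trees~\cite{pt14} improve the last term to
$O(1+\lg n/\lg w)$. Even for membership with polylogarithmic update time,
the trade-off of Pagh~\cite{pagh} has query time polynomial in $\lg\lg n$.

We borrow from these works. Measuring progress by the double logarithm
of the number of remaining keys is the idea behind exponential search
trees. The wide steps of Section~\ref{sec:wide} are the parallel hashing
of Beame and Fich, and their width is balanced as in~\cite{pt06}.
Combining the logarithmic method~\cite{bs,ovl} with a prefix search to
obtain a deterministic dictionary follows Pagh~\cite{pagh}. Separating
keys by residues modulo small primes goes back to~\cite{fks}. What is
new here is the search of Lemma~\ref{lem:search}, and the way it is made
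to supply its own dictionaries.

\subsection{Details of the model}\label{sec:model}

We use the word RAM with $w$-bit words and the usual arithmetic,
including multiplication and division, and bitwise operations. Integers
of $O(w)$ bits can be handled in constant time. We assume that $w$
exceeds a constant, chosen after all other constants, so that constant
factors can be absorbed into powers of~$w$. Space is the length of the
used prefix of memory.

Until Section~\ref{sec:linear} there are no deletions. Memory is taken
from the end of a common pool and never freed. Long computations run as
\emph{background jobs}, which are suspended and resumed. The memory of
such a job is charged to the preceding period of insertions, which is at
least as long as the period over which the job is spread. Each bound on
insertion time below therefore also bounds the space per insertion. When
an update to a structure runs in the background, we keep two copies, and
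update one after the other while queries use the idle copy.

We use five known results. All are deterministic and hold in the worst
case.
\begin{enumerate}
\item \emph{Fusion trees}~\cite{fw,pt14}. A set of $m$ keys can be kept
  in $O(m)$ words, with updates, predecessor queries and selection by
  rank in $O(1+\lg m/\lg w)$ time. The longest common prefix of two words
  can be found in constant time. These operations use a few constants
  depending only on $w$, computed once.
\item \emph{Van Emde Boas trees}~\cite{veb}. A subset of $[M]$ can be
  kept in $O(M)$ words, initialized in $O(M)$ time, with updates and
  predecessor queries in $O(\lg\lg M)$ time.
\item \emph{Zeroing}~\cite[Theorem 5]{ds}. Let $M$ counters start at
  zero. In each round they grow by at most $\tau$ in total, and then a
  largest one is reset to zero. No counter ever exceeds $\tau(2+\ln M)$.
\item \emph{List labeling}~\cite{willard92}. A list of at most $M$ items
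  can be given increasing labels in $[O(M)]$, in $O(M)$ space, so that
  inserting an item takes $O(\lg^2M)$ time and label changes.
\item \emph{Multiplicative hashing}~\cite{raman}. Given $m\ge2$ integers
  of $g\le w$ bits and $\lambda$ with $2\lceil\log m\rceil\le\lambda\le g$,
  one can find in $O(m^2w)$ time a multiplier $\gamma<2^g$ for which the
  top $\lambda$ bits of $\gamma y\bmod2^g$ distinguish these integers~$y$.
\end{enumerate}

\section{Weighted Tries}\label{sec:trie}

Consider a trie into which strings of length at most $D$ are inserted.
Every node has an array of pointers to its children. The \emph{weight}
$|v|$ of a node is the number of inserted strings that pass through it
or end there. Given a threshold $H\ge4$, we call $v$ \emph{heavy} if
$|v|\ge H$, and \emph{light} otherwise.

A query is a string $x$ of length $D$, any digit of which is available
in constant time. Its \emph{path} consists of the nodes $v_0,v_1,\dots$
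that are prefixes of $x$. To \emph{locate} $x$ is to find a node on its
path that is either light or the last node of the path. The
\emph{scale} at depth $d$ is
\[
 \sigma(d)=\begin{cases}
   \log\log|v_d| & \text{if $v_d$ exists and is heavy,}\\
   -\infty & \text{otherwise.}
 \end{cases}
\]
It is nonincreasing in $d$. From a heavy node $v_d$, we have two ways of
jumping down the path.

\begin{description}
\item[A probe] with \emph{budget} $s$ to depth $d'>d$ returns $v_{d'}$
  or fails. It may fail only if $\sigma(d')<\sigma(d)-s$.
\item[A step] of \emph{width} $h$ and \emph{gain} $\delta$ takes a
  \emph{gap} $g$, which is a power of $h$. It returns a node $v_{d+ig}$
  with $0\le i<h$, such that $i=h-1$ or
  $\sigma(d+(i+1)g)<\sigma(d)-\delta$.
\end{description}
The width is always a power of two. A probe with budget $1$ gives a step
of width $2$ and gain $1$.

\subsection{Searching}

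Binary search with probes of budget $1$ finds the place where the scale
drops, and a child pointer crosses it. However, the earlier failures
then become useless: a node that was too light to be seen from the old
position may be visible from the new one. Starting again after every
drop gives the product of $\lg D$ and the number of scales.

Our remedy is to confirm a failure by a more expensive probe, with a
budget proportional to the work that depends on that failure. If a
confirmed failure is later overturned, the scale has fallen far enough
to pay for the lost work.

\begin{lemma}\label{lem:search}
Let $b\ge1$ bound the difference between the scales of any two heavy
nodes, and let $s_{\max}\le2b$ be a power of two. Suppose that steps of
width $h$ and gain $\delta\le1$ take constant time, and that a probe with
budget $s\in\{1,2,4,\dots,s_{\max}\}$ takes time at most $t_s$. Put
$\mu=\lceil\sum_st_s/s\rceil$ and $a=\lceil\log_h(D+1)\rceil$. Then a
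query can be located in time
\[
  O\bigl(a\,(1+b/s_{\max})+\mu\,b\,(1/\delta+\lg s_{\max})\bigr).
\]
\end{lemma}

\begin{proof}
We keep a current node, which starts at the root and only moves down the
path. The whole search stops as soon as this node is light. The
\emph{drop} of a computation is the scale at its start minus the scale of
its last heavy current node. We include constant bookkeeping costs in
the times of steps and probes. Gaps are represented by their exponents,
and depths beyond $D$ have no nodes.

Call a routine \emph{$(m,s)$-narrowing} if, given a gap $g$ and started
at depth $d$, it moves to a depth $d'\ge d$ such that
\begin{equation}\label{eq:narrow}
  d'+g\ge d+gh^m\qquad\text{or}\qquad\sigma(d'+g)<\sigma(d)-s .
\end{equation}
Say that it has \emph{cost} $(\alpha,\beta)$ if its time is at most
$\alpha$ plus $\beta$ times its drop. A step is $(1,\delta)$-narrowing
with cost $(O(1),0)$. We combine routines in two ways.

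\paragraph{Composition.}
Given an $(m_1,s)$-narrowing and an $(m_2,s)$-narrowing routine, run the
first with gap $G=gh^{m_2}$, reaching depth $d_1$. Then run the second
with gap $g$, reaching $d_2$. The result is $(m_1+m_2,s)$-narrowing.
Indeed, if $\sigma(d_2+g)<\sigma(d_1)-s$ we are done, because
$\sigma(d_1)\le\sigma(d)$. Otherwise $d_2+g\ge d_1+G$, and either
alternative of~\eqref{eq:narrow} for the first routine carries over from
$d_1+G$ to $d_2+g$. Costs $(\alpha_1,\beta)$ and $(\alpha_2,\beta)$
combine to $(\alpha_1+\alpha_2,\beta)$.

\paragraph{Confirmation.}
Given an $(m,s)$-narrowing routine of cost $(\alpha,\beta)$ and a budget
$s'$, make the following \emph{attempt}. Run the routine from the current
depth $d$, reaching $d'$. If $d'+g\ge d+gh^m$, return. Otherwise probe
depth $d'+g$ with budget $s'$. If the probe fails, return. If it
succeeds, move to the node found and start a new attempt.

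The result is $(m,s')$-narrowing. In both returning cases,
\eqref{eq:narrow} holds with $s'$ relative to the start of the last
attempt, and hence relative to any earlier depth. A new attempt is made
only if the second alternative of~\eqref{eq:narrow} held for the old
one, so the scale falls by more than $s$ between the starts of
consecutive attempts. The new cost is therefore
\[
  \bigl(\alpha+t_{s'},\ \beta+(\alpha+t_{s'})/s\bigr).
\]

\paragraph{The search.}
Let $\mathcal R_0$ be the composition of $\mu$ steps, confirmed with
budget $1$. Let $\mathcal R_i$ be the composition of two copies of
$\mathcal R_{i-1}$, confirmed with budget $2^i$. Then $\mathcal R_i$ is
$(\mu2^i,2^i)$-narrowing, and its cost $(\alpha_i,\beta_i)$ satisfies
\[
 \alpha_0=O(\mu),\quad\beta_0=\alpha_0/\delta,\qquad
 \alpha_i=2\alpha_{i-1}+t_{2^i},\quad
 \beta_i=\beta_{i-1}+\alpha_i/2^{i-1}.
\]
By the choice of $\mu$, we have
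$\alpha_i/2^i=\alpha_0+\sum_{j=1}^it_{2^j}/2^j=O(\mu)$. Hence
$\beta_i=O(\mu(1/\delta+i))$.

Compose $\lceil a/(\mu s_{\max})\rceil$ copies of
$\mathcal R_{\log s_{\max}}$, and run the result with gap $1$. Since
$h^a>D$, it ends at depth $D$, or at a depth $d'$ with
$\sigma(d'+1)<\sigma(d)-s_{\max}$. Follow the child pointer for the next
digit of $x$. If there is no such child, or it is light, then $x$ is
located. Otherwise repeat from that child. There are at most
$1+b/s_{\max}$ repetitions, and the total drop is at most $b$. The time is
\[
 O\bigl((1+b/s_{\max})(a+\mu s_{\max})+\mu(1/\delta+\lg s_{\max})\,b\bigr),
\]
which is the claimed bound because $s_{\max}\le2b$.
\end{proof}

\subsection{Coping with insertions}\label{sec:probes}

A probe is a lookup in a dictionary of descendants. Only descendants of
large weight need to be present. These appear rarely, so the dictionary
can afford slow insertions.

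Let $B\ge w$ be a power of two. We assume that the trie has depth at most
$B^3$ and alphabet size at most $B^6$, and receives at most $2^{4w}$
strings. We also assume that each node has a \emph{name} of at most $3w$
bits that identifies it among the nodes of its depth. For a query or an
inserted string, the name of any prefix must be computable in constant
time.

\begin{lemma}\label{lem:probes}
Let $C\ge c+3$ be an integer constant and let $H=B^{2C}$. Fix a set of at
most $w$ positive integer budgets. Suppose that for each budget $s$,
every word length, and all admissible $B'$ and $k'\le4C\cdot2^s$, there
is a $(B',k')$-dictionary of exponent $c$ with lookup time $T_s$. Then
the trie can be maintained with insertion time $B^{O(1)}$, so that probes
with budget $s$ take $O(T_s)$ time. The exponent of the insertion time
does not depend on $c$ or $C$.
\end{lemma}

\begin{proof}
The \emph{class} of $v$ is $\lceil\log|v|\rceil$. From its creation on,
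each node $v$ keeps one structure for every depth $d'$ below it, every
budget $s$, and every $r$ with $\log H\le r\le4w$. The structure is
maintained while $|v|\le2^r$, and probes use the one whose $r$ is the
current class of $v$.

\paragraph{Selecting descendants.}
For a threshold $\theta$, divide the insertions through $v$ into rounds
of length
\[
  \tau=\lfloor\theta/(r+4)\rfloor .
\]
At the end of each round, select a heaviest descendant at depth $d'$ that
has not been selected before, if there is one. A background job
\emph{publishes} it during the next round. Balanced search trees keep
track of the weights and the selected nodes in $O(w)$ time per insertion.

Apply the zeroing theorem to the weights of the unselected descendants,
of which there are at most $2^r$. None exceeds $\tau(2+r)$, and a
selected one gains at most $\tau$ before it is published. Consequently,
\begin{equation}\label{eq:published}
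 \text{while $|v|\le2^r$, every descendant at depth $d'$ of weight at
 least $\theta$ is published.}
\end{equation}

\paragraph{Publishing them.}
Take $\theta=2^z$, where $z=\max\{\lfloor(r-1)/2^s\rfloor,\log H\}\le r$.
To publish a node is to insert its name, with a pointer to it, into a
$(B',k')$-dictionary with
\[
  B'=2^{\lfloor z/C\rfloor}\ge B^2,\qquad k'=\lceil r/\log B'\rceil .
\]
Since $r\le2^s(z+1)\le2^{s+1}z$ and $\log B'\ge z/(2C)$, we have
$k'\le4C\cdot2^s$. Also $2^r\le B'^{\,k'}\le2^{2r}\le2^{8w}$ and
$B'\ge8w$. The dictionary is thus large enough, and its parameters are
admissible on a machine with $8w$-bit words. We simulate that machine
with constant slowdown.

A job inserts into two copies of the dictionary, which the first job also
initializes. It takes at most $4B'^{\,c}\le B'^{\,C-2}\le\tau$ simulated
instructions. One instruction per insertion through $v$ therefore
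suffices. An insertion into the trie creates at most $B^3$ nodes and
touches $O(B^6w^2)$ structures, spending $O(w)$ time on each. This is
$B^{O(1)}$ in total, regardless of $c$ and $C$.

A probe looks up the name of the prefix of $x$ of length $d'$. If it
finds nothing, then by~\eqref{eq:published} the node $v_{d'}$ is absent
or has weight below $\theta$. In the latter case it is light, or its
weight is below $2^{(r-1)/2^s}<|v|^{1/2^s}$. In every case its scale is
less than that of $v$ by more than~$s$.
\end{proof}

\section{Solution for Membership and Retrieval}\label{sec:memb}

We now prove Theorem~\ref{thm:dict}. The binary trie of the keys is too
deep for this purpose, as its depth is unrelated to $k$. We instead write
keys in a mixed radix, chosen as they arrive, so that $O(k^2)$ digits
suffice. Note that $k\le w\le B$. A lookup before each insertion lets us
assume that the inserted keys $x_1,x_2,\dots$ are distinct. We also keep
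them in a balanced tree ordered by index.

\subsection{Levels and versions}

There are $k$ levels, and level $j$ has \emph{period} $p_j=B^{k-j}$.
After $t$ insertions, the \emph{current version} of level $j$ is number
$\lfloor t/p_j\rfloor$. For $j\ge2$, the \emph{parent} of version $\nu$
of level $j$ is version $\lfloor\nu/B\rfloor$ of level $j-1$. Thus the
parent of a current version is current. Put
\[
 e_0(\nu)=0,\qquad e_j(\nu)=\max\{0,(\nu-1)p_j\}\quad(1\le j<k),\qquad
 e_k(\nu)=\nu .
\]
Version $\nu$ of level $j$ holds the keys $x_i$ with
$e_{j-1}(\lfloor\nu/B\rfloor)<i\le e_j(\nu)$. There are fewer than
$2Bp_j$ of them, and the current versions partition the inserted keys.

Each version has primes $q_1,\dots,q_{2k+1}$ and moduli $M_i=M_{i-1}q_i$.
Here $M_0$ is the last modulus of the parent, or $1$ at level $1$. We
choose $q_i$ among the first $Bw$ primes to minimize the number of pairs
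of keys of this version that agree modulo $M_i$. A nonzero difference of
two keys has at most $w$ prime divisors. By averaging, each choice
divides the number of agreeing pairs by at least $B$. There are fewer
than $2B^{2k}\le B^{2k+1}$ pairs to begin with, so
\begin{equation}\label{eq:distinct}
 \text{the keys of a version are distinct modulo its last modulus.}
\end{equation}
Counting agreeing pairs by sorting, we find all the primes in $B^{O(1)}$
time per key, plus $B^{O(1)}$. We store $\min\{M_i,2^w\}$ in place of
$M_i$, which changes no quotient or remainder of a key.

\subsection{The trie}

A version assigns to any $x\in[2^w]$ the $2k+1$ digits
$\lfloor x/M_{i-1}\rfloor\bmod q_i$. We tag the first of them with the
version number modulo $B+1$, which distinguishes versions with the same
parent, as well as the versions of level $1$. The \emph{string of $x$} in
a version consists of the digits assigned by its ancestors, starting at
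level $1$, followed by its own.

All versions share one trie. Each version inserts the strings of its keys
in that version, and the strings remain when it stops being current. The
depth is $D=k(2k+1)\le B^3$. The primes are at most $(Bw)^2$, so the
alphabet has size at most $B^6$. A prefix ending with digit $i$ of
version $\nu$ is identified, among those of its length, by the pair
$(\nu,\,x\bmod M_i)$. This pair is its name.

\paragraph{Building the versions in time.}
Version $0$ of every level is empty and is set up at initialization. For
$j<k$, version $\nu\ge1$ is built during the $p_j/2$ insertions that
follow time $(\nu-1)p_j$. All its keys are known by then. Its parent
$\nu'=\lfloor\nu/B\rfloor$ is also complete, since either $\nu'=0$ or the
parent was finished by time
\[
  \nu'p_{j-1}-p_{j-1}/2\le(\nu-B/2)p_j\le(\nu-1)p_j .
\]
The first half of the job chooses the primes. The second half inserts the
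strings, at most $8B$ whole strings per dictionary insertion. Version
$\nu$ of level $k$ is built entirely during insertion $\nu$, when its
parent is again complete.

Thus each version is complete when it becomes current, and before work on
its children begins. A dictionary insertion causes at most $8Bk$ trie
insertions and $B^{O(1)}$ other work. The trie receives at most
$B^{k+3}\le2^{4w}$ strings in all.

\paragraph{Answering a lookup.}
Each node $v$ has a sorted array $A(v)$ of the keys whose strings end at
$v$ or at an ancestor of $v$, with their data. By~\eqref{eq:distinct}
there are at most $k$ such keys. The array is fixed when $v$ is created.
Indeed, a string ending at a proper ancestor belongs to a version that is
already complete, and a string ending at $v$ is the one that creates $v$.

After each insertion, we copy the numbers, primes and moduli of the
current versions into an array indexed by depth. To look up $x$, we query
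the trie with the string of $x$ in the current version of level $k$. Its
digits and names are available in constant time. If $x$ has been
inserted, it belongs to some current version, and its string there ends
at a node on the query path. Hence $x\in A(v)$ for the last node $v$ of
the path.

Following child pointers to that node gives a $(B,k)$-dictionary with
lookup time $O(k^2)$ and some absolute exponent $c_1$. We call it the
\emph{simple} dictionary.

\subsection{The recursion}

For larger $k$, we locate the query by Lemma~\ref{lem:search}, with the
probes of Lemma~\ref{lem:probes} and $H=B^{2C}$. The search may end at a
light node. So each node $v$, while it is light, also keeps a simple
$(B,2C)$-dictionary of the keys whose strings have been inserted through
it. These parameters are admissible when $k\ge2C$. If the search ends at
$v$ and $x$ is present, then its string ends at or above $v$, and
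$x\in A(v)$, or else it ends below $v$, in which case $v$ is light and
$x$ is in the simple dictionary of $v$. Checking both takes $O(\lg k)$
time.

\paragraph{Insertion time.}
Each of the $8Bk$ trie insertions costs the time given by
Lemma~\ref{lem:probes}, plus at most $D+1$ array constructions,
initializations of simple dictionaries, and insertions into them. The
total is at most $B^{c_0}$ for an absolute constant $c_0\ge c_1$.
Crucially, $c_0$ depends neither on $C$ nor on the dictionaries used for
the probes. We can therefore fix $C=c_0+3$, and use dictionaries of this
same construction for the probes. The exponent is $c_0$ at every depth of
the recursion.

\paragraph{Lookup time.}
Let $c_2=\lceil\log4C\rceil$ and $b_0=2c_2+2$. A probe with budget $s$
needs dictionaries with $k'\le2^{s+c_2}$. Whenever $k\le2^{b_0}$ we use
the simple dictionary. In particular, probes with budget $1$ take
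constant time, and they serve as steps with $h=2$ and $\delta=1$.

Let $b^*=\lg k$ for the dictionary that we finally want. Put
\[
 \rho=2^{\lceil\sqrt{\lg b^*\lg\lg b^*}\,\rceil},
\]
let $J\ge0$ be least with $b_0\rho^J\ge b^*$, and let
$\Lambda=\lg(b_0\rho^J)=O(\lg b^*)$. For $j=0,\dots,J$ we find a number
$f_j$ with the following property: for every integer
$1\le b\le b_0\rho^j$, every word length, and all admissible $B$ and
$k\le2^b$, lookups take time at most $bf_j$. The simple dictionary gives
$f_0=O(1)$.

For $j\ge1$ and $2^{b_0}<k\le2^b$, let $s_{\max}$ be the largest power of
two not exceeding $\max\{1,b/(2\rho)\}$. Then $b/s_{\max}\le4\rho$ and
$s_{\max}+c_2\le b_0\rho^{j-1}$. By induction, a probe with budget
$s\le s_{\max}$ takes time $t_s=O(sf_{j-1})$, including the constant
slowdown for simulating longer words. Hence $\mu=O(\Lambda f_{j-1})$.
Weights are at most $B^{k+3}$, so the scales of heavy nodes differ by at
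most $\log(k+3)\le b+2$. Moreover $a=O(\lg D)=O(b)$.
Lemma~\ref{lem:search} now bounds the lookup time by
$O(b\rho+b\Lambda^2f_{j-1})$. We may therefore take
\[
  f_j=O(\rho+\Lambda^2f_{j-1}),
\]
with an absolute hidden constant. It follows that
$f_J\le\rho\cdot\Lambda^{O(J+1)}$. Since $J\le1+\lg b^*/\log\rho$, we get
$\log f_J=O(\sqrt{\lg b^*\lg\lg b^*})$. This proves
Theorem~\ref{thm:dict}.

\section{Solution for Predecessor Search}\label{sec:pred}

Let $h$ be a power of two with $2\le h\le w$, to be chosen at the end,
and let $B$ be the least power of two that is at least $w^h$. We first
allow $B^{O(1)}$ time and space per insertion, and no deletions.

\begin{lemma}\label{lem:slow}
A set of $O(n)$ keys can be maintained with $B^{O(1)}$ worst-case time
and $B^{O(1)}$ space per insertion, so that predecessor queries take time
$O(\lg w/\lg h+h\,L\,F(L))$.
\end{lemma}

We use the ordinary binary trie of the keys, with depth $w$ and prefixes
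as names. Each node stores its prefix and an array of its ancestors. We
take $H=B^{2C}$ for a sufficiently large constant $C\ge c_0+3$. Probes
come from Lemma~\ref{lem:probes} and Theorem~\ref{thm:dict}. It remains
to provide steps of width~$h$.

\subsection{Wide steps}\label{sec:wide}

Fix a node $v$ at depth $d$, a gap $g\le w$, and a class $r$ with
$\log H\le r\le w$. The \emph{checkpoints} are the depths $d+ig\le w$
with $1\le i<h$. The $g$ bits that lead to a checkpoint form a
\emph{chunk}. At each checkpoint, run the selection process of
Section~\ref{sec:probes} with threshold
\[
  \theta=2^{\lfloor(r-1)(1-1/(Ch))\rfloor}.
\]
These processes share their rounds. To publish the newly selected nodes,
we build the following table from scratch.

There are at most $2^r/\tau\le8(r+4)2^{r/(Ch)}\le w^22^{r/(Ch)}$ rounds.
So the paths from $v$ to the selected nodes contain at most
$m=\lfloor w^42^{r/(Ch)}\rfloor$ chunks. Let $\lambda=2\lceil\log m\rceil$.
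Find a multiplicative hash function to $\lambda$ bits that is injective
on these chunks. If $g\le\lambda$, use the identity instead.

All chunks of a query can be hashed together in constant time. Mask out
the even-numbered chunks, multiply by $\gamma<2^g$, and keep the top
$\lambda$ bits of each remaining chunk's field. The products do not
overlap, because they start $2g$ bits apart. Do the same for the other
chunks, and combine the two results into one word, the \emph{signature}.
Since $w^h\le B\le2^{r/(2C)}$, the number of possible signatures is at most
\[
  2^{\lambda h}\le(4w^8)^h\,2^{2r/C}\le B^9\,2^{2r/C}\le2^{7r/C}.
\]

Let $V$ consist of $v$, the selected nodes, and their ancestors at
checkpoints. For every possible signature, record the deepest node of $V$
whose chunks below $v$ hash to a prefix of that signature. Injectivity
makes this node unique. Store the table in a simple
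$(2^{\lceil7r/C\rceil},1)$-dictionary. The whole construction takes
$2^{O(r/C)}$ time, with an absolute hidden constant. For large $C$ this
is at most $2^{r/2}\le\tau$, so it fits in one round.

To make a step, use the table for the current class of $v$, and look up
the signature of $x$. Let $v'$ be the node recorded. Any node of $V$ on
the path of $x$ matches the signature, so by injectivity it is $v'$ or an
ancestor of $v'$. Compute the longest common prefix of $x$ and $v'$, and
return the ancestor of $v'$ at the last checkpoint within that prefix,
or $v$ if there is none. This is the deepest node of $V$ on the path. If
no table exists yet, or $g>w$, return $v$.

Suppose that the returned node has depth $d+ig$ with $i<h-1$.
By~\eqref{eq:published}, the node of the path at depth $d+(i+1)g$ is
absent or has weight less than $\theta\le|v|^{1-1/(Ch)}$. Its scale is
thus less than $\sigma(d)-1/(Ch)$. We have obtained constant-time steps
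of width $h$ and gain $\delta=1/(Ch)$, adding $w^{O(1)}$ to the insertion
time.

\begin{proof}[Proof of Lemma~\ref{lem:slow}]
Scales differ by $O(L)$. Apply Lemma~\ref{lem:search} with $b=\Theta(L)$
and $s_{\max}\in[b,2b]$. By Theorem~\ref{thm:dict}, $t_s=O(sF(L))$, so
$\mu=O(F(L)\lg L)$. Absorbing powers of $\lg L$ into $F$, we locate $x$
in time $O(\lg w/\lg h+hLF(L))$.

Keep the keys in a sorted doubly linked list, and let each node point to
its smallest and largest key. Each light node also has a fusion tree of
its keys, rebuilt at every insertion through it in $B^{O(1)}$ time. If
the search ends at a light node, its fusion tree gives a neighbor of $x$
in $O(1+\lg H/\lg w)=O(h)$ time. If it ends at the last node of the
path, then the smallest or largest key of that node is $x$ or a neighbor
of $x$. In both cases the list gives the predecessor.
\end{proof}

\subsection{Deletions and linear space}\label{sec:linear}

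The remaining work is a worst-case form of the usual bucketing. We first
describe a structure that starts empty and supports $N=O(n)$ updates in
$O(N)$ words, after $O(N)$ initialization time.

Partition the universe into intervals called \emph{buckets}, kept in a
linked list. Their left endpoints are stored in the structure of
Lemma~\ref{lem:slow}, and are never deleted. Let $\tau=B^{O(1)}$ be large
enough that one endpoint can be added to two copies of that structure,
and to a list labeling, in $\tau$ instructions. We also let $\tau$ bound
the space this takes. Put $Z=8\tau(w+2)$. If $N<Z$, a single fusion tree
handles everything in $O(h)$ time, so assume $N\ge Z$.

\paragraph{Inside a bucket.}
A new bucket has at most $Z/2$ keys. They lie in an \emph{inherited}
fusion tree, possibly shared with one neighbor, and the bucket also gets
an empty fusion tree of its \emph{own}. An insertion goes into the
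bucket's own tree, and moves up to four keys of the bucket there from
the inherited tree. Deletions and queries use both trees, ignoring keys
outside the interval. After $Z/8$ insertions, all keys of the bucket are
in its own tree. We will see that every tree has at most $Z$ keys, so
each of these operations takes $O(h)$ time.

\paragraph{Splitting.}
Each bucket counts its insertions beyond the first $Z/8$. At the end of
each round of $\tau$ updates, take a bucket with the largest counter, if
that counter is positive. A list of the distinct counter values, each
with its list of buckets, makes this a constant-time operation. If the
bucket has more than $Z/2$ keys, cut it at its median key. The resulting
one or two buckets count as new, and inherit its own tree.

By the zeroing theorem, no counter exceeds $\tau(w+2)=Z/8$. Thus a bucket
never has more than $Z/2+Z/8+Z/8$ keys, and each half has at most $Z/2$,
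as required. Each renewal uses up $Z/8$ insertions, so there are
$M=O(N/Z)$ buckets over time. Their fusion trees, set up in advance, take
$O(N)$ words, and the endpoints take $O(M\tau)=O(N)$.

A new endpoint is inserted in the background during the next round. In
the meantime its bucket is \emph{pending}. There is at most one pending
bucket, so one endpoint query and one move along the list find the
bucket of any key.

\paragraph{Skipping empty buckets.}
Give the buckets increasing labels in $[O(M)]$, and keep the labels of
the nonempty ones in a van Emde Boas tree. An update changes this tree at
most once, in $O(L)$ time. For a pending bucket, compute the necessary
relabeling on a private copy. Then apply the $O(\lg^2M)$ changes, one per
update: first the decreases from left to right, then the increases from
right to left. The labels stay in order throughout. Finally label the
pending bucket.

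The predecessor of $x$ is the largest of three candidates. The first is
its predecessor within its own bucket. The second is the largest key of
the pending bucket, if that bucket lies to the left. The third is the
largest key of the nearest nonempty labeled bucket to the left. We find
the last of these in the van Emde Boas tree, starting from the left
neighbor if the bucket of $x$ is itself pending.

\paragraph{Following the size of the set.}
We use global rebuilding~\cite{ovl}. If a phase starts with $n_0$ keys,
it lasts for $\max\{1,\lfloor n_0/4\rfloor\}$ updates. During the phase
we initialize a new structure with $N=\Theta(n_0+1)$. We copy the keys
into it in decreasing order, a constant number per update, and also apply
to it any update in the range already copied. It takes over when the
phase ends, and the old structure is erased during the next phase. The
size of the set changes by only a constant factor during the life of a
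structure. At most three structures exist at once, and we interleave
their memory addresses. The space is therefore $O(n)$, and every
operation takes worst-case time
\[
  O\bigl(\lg w/\lg h+h\,L\,F(L)\bigr).
\]

\paragraph{Choosing the width.}
Let $y=\lg w/L$, and let $h$ be the largest power of two not exceeding
$\max\{2,y^{1/4}\}$. Then $\lg h=\Theta(\lg y)$, and
\[
 h\,L\,F(L)\le Lh^2+L\,F(L)^2
   =O\bigl(L\sqrt y+L\,F(L)^2\bigr)
   =O\left(\frac{\lg w}{\lg y}+L\,F(L)^2\right).
\]
The function $F^2$ has the same form as $F$. In any phase in which the
bound $O(1+\lg n/\lg w)$ is smaller, we use a single fusion tree instead.
This completes the proof of Theorem~\ref{thm:main}.

\small
\begin{thebibliography}{99}

\bibitem{andersson}
A.~Andersson. Faster deterministic sorting and searching in linear space.
In \emph{Proc.\ 37th FOCS}, 1996.

\bibitem{at}
A.~Andersson and M.~Thorup. Dynamic ordered sets with exponential search
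trees. \emph{Journal of the ACM}, 54(3), 2007.

\bibitem{beame}
P.~Beame and F.~E. Fich. Optimal bounds for the predecessor problem and
related problems. \emph{Journal of Computer and System Sciences},
65(1):38--72, 2002.

\bibitem{bs}
J.~L. Bentley and J.~B. Saxe. Decomposable searching problems I:
Static-to-dynamic transformation. \emph{Journal of Algorithms},
1(4):301--358, 1980.

\bibitem{demaine}
E.~D. Demaine, F.~Meyer auf der Heide, R.~Pagh, and M.~P\v{a}tra\c{s}cu.
De dictionariis dynamicis pauco spatio utentibus. In \emph{Proc.\ 7th
LATIN}, 2006. arXiv:cs/0512081.

\bibitem{ds}
P.~F. Dietz and D.~D. Sleator. Two algorithms for maintaining order in a
list. In \emph{Proc.\ 19th STOC}, pages 365--372, 1987.

\bibitem{dm}
M.~Dietzfelbinger and F.~Meyer auf der Heide. A new universal class of
hash functions and dynamic hashing in real time. In \emph{Proc.\ 17th
ICALP}, pages 6--19, 1990.

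\bibitem{veb}
P.~van Emde Boas. Preserving order in a forest in less than logarithmic
time and linear space. \emph{Information Processing Letters},
6(3):80--82, 1977.

\bibitem{fks}
M.~L. Fredman, J.~Koml\'os, and E.~Szemer\'edi. Storing a sparse table
with $O(1)$ worst case access time. \emph{Journal of the ACM},
31(3):538--544, 1984.

\bibitem{fw}
M.~L. Fredman and D.~E. Willard. Surpassing the information theoretic
bound with fusion trees. \emph{Journal of Computer and System Sciences},
47(3):424--436, 1993.

\bibitem{hmp}
T.~Hagerup, P.~B. Miltersen, and R.~Pagh. Deterministic dictionaries.
\emph{Journal of Algorithms}, 41(1):69--85, 2001.

\bibitem{mehlhorn}
K.~Mehlhorn and S.~N\"aher. Bounded ordered dictionaries in
$O(\log\log N)$ time and $O(n)$ space. \emph{Information Processing
Letters}, 35(4):183--189, 1990.

\bibitem{nearly}
Nearly tight bounds for deterministic dynamic dictionaries. Preprint,
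arXiv:2612.29784, 2026.

\bibitem{ovl}
M.~H. Overmars and J.~van Leeuwen. Worst-case optimal insertion and
deletion methods for decomposable searching problems. \emph{Information
Processing Letters}, 12(4):168--173, 1981.

\bibitem{pagh}
R.~Pagh. A new trade-off for deterministic dictionaries. In
\emph{Proc.\ 7th SWAT}, 2000.

\bibitem{pt06}
M.~P\v{a}tra\c{s}cu and M.~Thorup. Time-space trade-offs for predecessor
search. In \emph{Proc.\ 38th STOC}, pages 232--240, 2006.

\bibitem{pt14}
M.~P\v{a}tra\c{s}cu and M.~Thorup. Dynamic integer sets with optimal
rank, select, and predecessor search. In \emph{Proc.\ 55th FOCS}, pages
166--175, 2014.

\bibitem{raman}
R.~Raman. Priority queues: Small, monotone and trans-dichotomous. In
\emph{Proc.\ 4th ESA}, pages 121--137, 1996.

\bibitem{ruzic}
M.~Ru\v{z}i\'c. Constructing efficient dictionaries in close to sorting
time. In \emph{Proc.\ 35th ICALP}, 2008.

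\bibitem{willard83}
D.~E. Willard. Log-logarithmic worst-case range queries are possible in
space $\Theta(N)$. \emph{Information Processing Letters}, 17(2):81--84,
1983.

\bibitem{willard92}
D.~E. Willard. A density control algorithm for doing insertions and
deletions in a sequentially ordered file in a good worst-case time.
\emph{Information and Computation}, 97(2):150--204, 1992.

\bibitem{yz}
S.~Yingchareonthawornchai and G.~Zuzic. Constant-time dynamic
dictionaries need randomness. Preprint, arXiv:2612.15100, 2026.

\end{thebibliography}

\end{document}
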